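\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{times}
\usepackage{amsthm,amsmath,amsfonts}
\usepackage{hyperref}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{Induced removal in the integers and morphisms of nilspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Induced removal lemmas are known for graphs, hypergraphs and vector spaces over a fixed finite field. We prove one for the integers. Given any family of colored translation invariant linear patterns, finite or infinite and of arbitrary complexity, a coloring of $\{1,\dots,N\}$ in which the patterns are rare can be changed at a few places so that none of them remains. We obtain that every property of words which is inherited by arithmetic subsequences is testable with one-sided error. We also show that induced removal is false in finite cyclic groups, already for a single colored progression of length eight. The main tool is the Haar measure on the space of morphisms from $\Z$ to a compact nilspace.
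\end{abstract}

\tableofcontents

\section{Introduction}

Our basic objects are words and their arithmetic subsequences. Throughout the paper $[N]=\{1,2,\dots,N\}$ and the number $r$ of colors is fixed.

\begin{definition} A {\bf word} of length $N$ is a map $c:[N]\to[r]$. An {\bf occurrence} of a word $w$ of length $n$ in $c$ is a pair $(a,d)\in[N]^2$ such that $a+(n-1)d\leq N$ and $c(a+(i-1)d)=w(i)$ for every $i\in[n]$. The {\bf density} $t(w,c)$ is the number of occurrences divided by $N^2$. If $\cF$ is a set of words then $c$ is {\bf $\cF$-free} if no member of $\cF$ occurs in $c$. Two words of length $N$ are {\bf $\epsilon$-close} if they differ in at most $\epsilon N$ places.
\end{definition}

A removal lemma says that if a configuration is rare then a small modification eliminates it. In the ordinary version the modification is a deletion, which never creates new copies. In the induced version we have to recolor, and so destroying one copy may create another. The induced removal lemma for graphs is due to Alon, Fischer, Krivelevich and Szegedy \cite{AFKS}. Alon and Shapira \cite{AS} extended it to infinite families and deduced that every hereditary graph property is testable. For hypergraphs see \cite{RS},\cite{AT}.

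Arithmetic removal was initiated by Green \cite{Gr}. The ordinary version is known for all systems of linear equations in the integers \cite{KSV},\cite{Sh}, and for progressions it holds in every finite abelian group \cite{KSV2}. The induced version has been developed in $\mathbb{F}_p^n$ with $p$ fixed. Bhattacharyya, Fischer, Hatami, Hatami and Lovett \cite{BFHHL} proved it for translation invariant patterns of bounded complexity. Fox, Tidor and Zhao \cite{FTZ} treated general patterns of complexity one, and Tidor and Zhao \cite{TZ} treated all patterns. This line of work left open what happens in the integers and in other abelian groups. We know of no earlier general result there, even for three term progressions.

\medskip

Our first theorem is the analogue of the Alon--Shapira theorem for the integers.

\begin{theorem}[Induced removal for progressions]\label{words} For every set $\cF$ of words and every $\epsilon>0$ there is a number $K$ with the following property. If a word $c$ satisfies $t(w,c)<1/K$ for every $w\in\cF$ of length at most $K$ then $c$ is $\epsilon$-close to an $\cF$-free word.
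\end{theorem}

A {\bf pattern} is a pair $H=(M,w)$, where $M$ is an integer matrix with $m$ columns whose row sums are zero, and $w\in[r]^m$. An {\bf instance} of $H$ in a word $c$ of length $N$ is a vector $x\in[N]^m$ with $Mx=0$ and $c(x_i)=w_i$ for every $i$. We denote by $t(H,c)$ the number of instances divided by $N^{m-\rk M}$.

\begin{theorem}[Induced removal for linear patterns]\label{patterns} For every set $\cH$ of patterns and every $\epsilon>0$ there are a finite set $\cH_0\subseteq\cH$ and $\delta>0$ with the following property. If a word $c$ satisfies $t(H,c)<\delta$ for every $H\in\cH_0$ then $c$ is $\epsilon$-close to a word which has no instance of any member of $\cH$.
\end{theorem}

Unlike ordinary removal, these statements do not carry over to finite abelian groups. We call a progression $a,a+d,\dots,a+7d$ {\bf alternating} if its colors are $0,1,0,1,0,1,0,1$ in this order.

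\begin{theorem}\label{cyclic} For every $\delta>0$ there are a finite cyclic group $G$ and a coloring $c:G\to\{0,1\}$ such that at most $\delta|G|^2$ pairs $(a,d)$ give an alternating progression, but every coloring that differs from $c$ in fewer than $|G|/8$ places has an alternating progression with eight distinct terms.
\end{theorem}

Three things are not settled here. We do not treat systems that are not translation invariant, we do not decide the case of cyclic groups of prime order, and we obtain no bounds for $K$ and $\delta$.

\subsection{The role of nilspaces in induced removal}

In $\mathbb{F}_p^n$ one partitions the space into boundedly many atoms using polynomials, and selects a well behaved sub-atom in each of them in a way that respects all linear configurations. In the integers the atoms are replaced by the points of a nilmanifold. There are infinitely many of them, and the map from a finer nilmanifold to a coarser one usually has no continuous section. We therefore do not select sub-atoms.

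Instead we take a sequence of words $c_j$ of length $N_j$ and show that $c_j$ is close to a word which occurs with positive density in the limit of the same sequence. For graphs this plan is due to Lov\'asz and Szegedy \cite{LS}. To carry it out we have to find, in the limit, a positive measure set of progressions of length $N_j$ which imitate $c_j$. Here we use an idea of Antol\'in Camarena and Szegedy \cite{ACS}: the morphisms into a compact nilspace form an iterated abelian bundle, and hence a probability space, even if the value at one point is prescribed. The main steps are the following.

\begin{enumerate}
\item The structure of the limit is approximated by a morphism $\phi$ into a nilspace $X$. The same $X$ describes $c_j$ through a morphism $\phi_j$.
\item The restriction of $\phi$ to a random progression is distributed according to the Haar measure on $\Hom(\Z,X)$. This measure has full support, so we can condition on the restriction being close to $\phi_j$.
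\item The probability of this condition tends to zero with $j$. Still, it tells nothing about a term $x$ of the progression beyond the value $\phi(x)$. Together with averaging over translations of $X$, this keeps the error terms small after conditioning.
\end{enumerate}

The second step is a nilspace form of the equidistribution theorem for progressions in nilmanifolds, due to Ziegler \cite{Zi} and in quantitative form to Green and Tao \cite{GT}. We give a direct proof, which also yields the third step.

\subsection{Facts about nilspaces}\label{facts}

A {\bf nilspace} is a set $X$ with families $C^n(X)\subseteq X^{\{0,1\}^n}$ of cubes satisfying the composition, ergodicity and gluing axioms of \cite{ACS}. It is {\bf $k$-step} if a $(k+1)$-cube is determined by all but one of its vertices. A {\bf morphism} is a cube preserving map. The cubes of an abelian group are the maps $v\mapsto x+v\cdot h$. All nilspaces denoted by $X$ will be compact, of finite step and of finite rank. We use the following results of \cite{ACS} (see \cite{Ca} for a detailed account).

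\begin{enumerate}
\item[(N1)] A $k$-step nilspace has factors $X=X_k,X_{k-1},\dots,X_0$ with projections $\pi_l$, where $X_0$ is a point and $X_l$ is a principal bundle over $X_{l-1}$ whose structure group $A_l$ is a compact abelian Lie group. If $\psi:\Z^m\to X_l$ is a morphism then the morphisms with the same projection to $X_{l-1}$ are exactly the maps $\psi+Q$, where $Q:\Z^m\to A_l$ is a polynomial of degree at most $l$.
\item[(N2)] Each $C^n(X)$ has a Haar probability measure, and these measures are compatible with the projections. The Haar measure on $C^l(X_l)$ is invariant under adding an element of $A_l$ at a single vertex. The Haar measure on $X=C^0(X)$ is denoted by $\mu_X$.
\item[(N3)] We say that $X$ is {\bf toral} if every $A_l$ is a torus. In this case the identity component $L$ of the translation group of $X$ is a nilpotent Lie group which acts continuously and transitively on $X$ and preserves $\mu_X$. The action descends to each $X_l$, where it commutes with $A_l$. Applying an element of $L$ to all vertices of a cube, or to the vertices of a face of codimension one, gives a cube.
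\item[(N4)] Up to isomorphism there are countably many compact $k$-step nilspaces of finite rank.
\end{enumerate}

Using (N4) we fix an enumeration of these nilspaces for each $k$. On each of them we fix a metric, and also metrics for the weak convergence of probability measures on the cube sets. A morphism from a finite abelian group to $X$ is {\bf $b$-balanced} if, for every $n\leq 1/b$, the image of a uniformly random $n$-cube has a distribution within distance $b$ of the Haar measure. We need two theorems of Candela and Szegedy \cite[Theorems 1.5 and 6.1]{CS}. For the second one see also \cite[Section 3]{CGS}.

\medskip

\noindent{\bf Regularity lemma:}~~{\it For every $k$, $\eta>0$ and $D:\mathbb{N}\to\mathbb{R}^+$ there is $m_0$ such that every function $h$ on a finite abelian group with $|h|\leq 1$ can be written, for some $m\leq m_0$, as
$$h=F\circ\phi+h_e+h_r.$$
Here $\phi$ is a $D(m)$-balanced morphism into one of the first $m$ nilspaces of step $k$, the function $F$ is $m$-Lipschitz with $|F|\leq 1$, all three terms are bounded by $3$, $\|h_e\|_1\leq\eta$ and $\|h_r\|_{U^{k+1}}\leq D(m)$.}

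\medskip

\noindent{\bf Prime order:}~~{\it If $X$ is not toral then there is $b>0$ such that for all large primes $p$ no morphism $\Z/p\Z\to X$ is $b$-balanced.}

\section{Morphisms on ultra product groups}

\subsection{Balanced morphisms}

We fix a non-principal ultrafilter $\omega$ on $\mathbb{N}$. A statement holds for {\bf most} $j$ if it holds on a set in $\omega$, and limits in $j$ are taken along $\omega$. Let $P_j$ be primes with $\lim P_j=\infty$ and let $\bG$ be the ultra product of the groups $\Z/P_j\Z$. We denote by $\mu$ the Loeb measure on every power of $\bG$. A bounded measurable function on $\bG$ is almost everywhere the limit of uniformly bounded functions on the finite groups. Thus the Gowers norms \cite{Gow} give seminorms on $\bG$, and the standard inequalities pass to the limit. Besides the Gowers--Cauchy--Schwarz inequality we use two of them. For functions bounded by $1$ we have
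\begin{equation}\label{box}
\Bigl|\E_{h_1,\dots,h_k}f(b+h_1+\dots+h_k)\prod_{i=1}^kB_i(h_1,\dots,h_k)\Bigr|\leq\|f\|_{U^k}
\end{equation}
if $B_i$ does not depend on $h_i$, and
\begin{equation}\label{neumann}
\Bigl|\E_{a,d}\prod_{n=1}^Nf_n(a+nd)\Bigr|\leq\min_n\|f_n\|_{U^N}.
\end{equation}

\begin{definition} A {\bf limit morphism} is a map $\phi:\bG\to X$ of the form $\phi=\lim\phi_j$, where each $\phi_j:\Z/P_j\Z\to X$ is a morphism. It is {\bf balanced} if for every $n$ the cube $v\mapsto\phi(x+v\cdot h)$, with $(x,h)\in\bG^{n+1}$ random, is distributed according to the Haar measure on $C^n(X)$.
\end{definition}

Limit morphisms are morphisms, since the cube sets are closed. By (N2), if $\phi$ is balanced then so is $\pi_l\circ\phi$.

\begin{lemma}\label{limreg} Let $h$ be a measurable function on $\bG$ with $|h|\leq 1$, let $k\geq1$ and $\eta>0$. Then $h=F\circ\phi+h_e+h_r$, where $\phi$ is a balanced limit morphism into a $k$-step toral nilspace, $F$ is continuous, the terms are bounded by $3$, $\|h_e\|_1\leq\eta$ and $\|h_r\|_{U^{k+1}}=0$.
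\end{lemma}

\begin{proof} We may assume that $h=\lim h_j$ with $|h_j|\leq1$. Let $S(m,b)$ be the set of indices $j$ for which $h_j$ has a decomposition as in the regularity lemma, with the given $m$ and with $b$ in place of $D(m)$. Suppose that for every $m$ there is a number $D(m)>0$ with $S(m,D(m))\notin\omega$. By the regularity lemma finitely many of these sets cover $\mathbb{N}$, which is impossible. Hence there is an $m$ such that $S(m,b)\in\omega$ for every $b>0$.

We can therefore choose decompositions of the functions $h_j$ with this $m$ and with $\lim b_j=0$. The nilspace is the same for most $j$, and it is toral by the theorem on prime order. The $m$-Lipschitz functions converge uniformly along $\omega$. Taking the limit of each term gives the statement.
\end{proof}

\subsection{The structured $\sigma$-algebra}

Let $\cZ_k$ be the $\sigma$-algebra on $\bG$ generated by all limit morphisms into $k$-step nilspaces. These $\sigma$-algebras increase with $k$, and we denote by $\cZ$ the $\sigma$-algebra that they generate. The next two lemmas belong to Szegedy's theory \cite{Sz}. We derive the form that we need from lemma \ref{limreg}.

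\begin{lemma}\label{orth} If $h$ is bounded and $\|h\|_{U^{k+1}}=0$ then $\E(h|\cZ_k)=0$.
\end{lemma}

\begin{proof} Products of nilspaces are nilspaces. So the functions $F\circ\phi$, with $F$ continuous and $\phi$ a limit morphism into a $k$-step nilspace, form an algebra which is dense in $L^2(\cZ_k)$. On the compact set $C^{k+1}(X)$ the vertex at $0$ is a continuous function of the other vertices. By the Stone--Weierstrass theorem $F(\phi(x))$ can be approximated, uniformly in $x\in\bG$ and $t\in\bG^{k+1}$, by finite sums of products $\prod_{v\neq 0}F_v(\phi(x+v\cdot t))$. The integral of $h(x)$ against such a product vanishes by the Gowers--Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{struct}
\begin{enumerate}
\item If $h$ is bounded and $\E(h|\cZ)=0$ then all Gowers norms of $h$ are zero.
\item Let $h_1,\dots,h_s$ be bounded $\cZ$-measurable functions and let $\eta>0$. Then there are a toral nilspace $X$, a balanced limit morphism $\phi:\bG\to X$ and continuous functions $F_i$ on $X$ such that $\|h_i-F_i\circ\phi\|_1\leq\eta$ for every $i$.
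\end{enumerate}
\end{lemma}

\begin{proof} Assume that $|h|\leq1$ and take the decomposition of lemma \ref{limreg} with error $\eta'$. By lemma \ref{orth} we have
\begin{equation}\label{condexp}
\|\E(h|\cZ_k)-F\circ\phi\|_1=\|\E(h_e|\cZ_k)\|_1\leq\eta'.
\end{equation}
In the first statement this gives $\|h-h_r\|_1\leq2\eta'$. Since $|h-h_r|\leq4$ and $\eta'$ is arbitrary, we get $\|h\|_{U^{k+1}}=0$.

For the second statement we choose $k$ and a partition of $\bG$ into sets $B_1,\dots,B_T\in\cZ_k$ such that each $h_i$ is within $\eta/2$ in $L^1$ of a function that is constant on the parts. Let $h=t/T$ on $B_t$. These step functions have the form $\Lambda_i\circ h$ with Lipschitz maps $\Lambda_i:\mathbb{C}\to\mathbb{C}$. We apply (\ref{condexp}) to $h$ with $\eta'$ small in terms of the Lipschitz constants, and put $F_i=\Lambda_i\circ F$.
\end{proof}

A continuous function $F$ on $X_l$ has {\bf vertical frequency} $\chi\in\hat{A_l}$ if $F(y+u)=\chi(u)F(y)$ for all $u\in A_l$. Finite sums of such functions are uniformly dense among the continuous functions on $X_l$.

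\begin{lemma}\label{vertical} If $\phi:\bG\to X$ is balanced and $F$ has a non-trivial vertical frequency $\chi$ on $X_l$ then $\|F\circ\pi_l\circ\phi\|_{U^l}=0$.
\end{lemma}

\begin{proof} The $2^l$-th power of this norm is an integral over $C^l(X_l)$ with respect to the Haar measure. Adding $u\in A_l$ at the vertex $0$ multiplies the integrand by $\chi(u)$ and preserves the measure by (N2).
\end{proof}

Let $\T=\mathbb{R}/\Z$ and let $\tau:\bG\to\T$ be the limit of the homomorphisms $x\mapsto x/P_j$. It is a limit morphism, so it is $\cZ$-measurable. The next lemma says that a balanced morphism which approximately determines $\tau$ determines it exactly.

\begin{lemma}\label{position} Let $\phi=\lim\phi_j$ be a balanced limit morphism into a toral nilspace $X$. Assume that $\|e^{2\pi i\tau}-F\circ\phi\|_1<1$ for some continuous $F$. Then there is a map $\theta:X\to\T$, which is $\pi_1$ followed by a continuous affine homomorphism, such that for most $j$
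$$\theta(\phi_j(x))=x/P_j+\tau_j\qquad\text{for all }x,$$
where $\tau_j\in\T$ and $\lim\tau_j=0$. In particular $\theta\circ\phi=\tau$.
\end{lemma}

\begin{proof} The function $F\circ\phi$ is not orthogonal to $e^{2\pi i\tau}$. For $l\geq2$, a function with zero $U^l$ norm is orthogonal to $e^{2\pi i\tau}$. By lemma \ref{vertical} we can thus replace $F$ successively by its averages over $A_k,\dots,A_2$ without changing the scalar product. We identify $X_1$ with the torus $A_1$. Approximating by trigonometric polynomials we find a character $\theta_0:X_1\to\T$ such that $e^{2\pi i\theta_0\circ\pi_1\circ\phi}$ is not orthogonal to $e^{2\pi i\tau}$. Each map $\theta_0\circ\pi_1\circ\phi_j$ is affine, so it has the form $x\mapsto m_jx/P_j+\tau_j'$. Orthogonality of characters gives $m_j=1$ in $\Z/P_j\Z$ for most $j$. We put $\theta=\theta_0\circ\pi_1-\lim\tau_j'$.
\end{proof}

\subsection{Random progressions}

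In this section $X$ is a $k$-step toral nilspace and $\phi:\bG\to X$ is a balanced limit morphism. The set $\Hom(\Z^m,X)$ of morphisms is compact in the topology of pointwise convergence. For $a,d\in\bG$ we define $\phi_{a,d}\in\Hom(\Z,X)$ by $\phi_{a,d}(n)=\phi(a+nd)$. If $f$ is a bounded measurable function on $\bG$ then $\nu_f$ denotes the complex measure on $\Hom(\Z,X)$ given by
$$\int\Psi\,d\nu_f=\int_{\bG^2}f(a)\Psi(\phi_{a,d})\,d\mu.$$
We write $\nu$ for the probability measure obtained from $f=1$.

\begin{lemma}\label{invariance} The measure $\nu_f$ is invariant under adding any polynomial $Q:\Z\to A_k$ of degree at most $k$ with $Q(0)=0$. The measure $\nu$ is invariant under adding any polynomial of degree at most $k$.
\end{lemma}

\begin{proof} Since $A_k$ is divisible, the polynomials of degree at most $k$ are generated by the monomials $n^lu$ with $0\leq l\leq k$ and $u\in A_k$. Those with $Q(0)=0$ are generated by the monomials with $l\geq1$. We fix $l$, and if $l=0$ then we assume that $f=1$.

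We write the points of $\Z^{k+1}$ as $(n,y_1,\dots,y_k)$. Let $Y$ be the union of the $k$ hyperplanes $y_i=0$ and let $z=(0,1,\dots,1)$. Expanding in binomial coefficients we see that a polynomial on $\Z^{k+1}$ which vanishes on $Y$ is zero if its degree is less than $k$, and is of the form $y_1\cdots y_ku$ if its degree is at most $k$. Applying (N1) to the factors one after the other, we obtain that a morphism $\Z^{k+1}\to X$ is determined by its values on $Y\cup\{z\}$.

For $(b,d,h_1,\dots,h_k)\in\bG^{k+2}$ consider the morphism
$$\Phi(n,y)=\phi(b+nd+y_1h_1+\dots+y_kh_k).$$
Let $\rho$ be the image in $\Hom(\Z^{k+1},X)$ of the measure $\mu$ weighted by $f(b+h_{l+1}+\dots+h_k)$. We claim that $\rho$ is invariant under adding $y_1\cdots y_ku$. By the previous paragraph and the Stone--Weierstrass theorem it is enough to test this on functions
$$\Phi\mapsto F(\Phi(z))\prod_{y\in Y'}F_y(\Phi(y)),$$
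where $Y'\subset Y$ is finite, the $F_y$ are continuous and $F$ has a vertical frequency $\chi$. Adding $y_1\cdots y_ku$ multiplies such a function by $\chi(u)$. So we have to show that its integral is zero if $\chi$ is non-trivial. We have $\Phi(z)=\phi(b+h_1+\dots+h_k)$. Each factor $F_y(\Phi(y))$ is independent of one of the variables $h_i$, and the weight is independent of $h_1$. The integral therefore vanishes by (\ref{box}) and lemma \ref{vertical}.

Now we restrict to the line on which $y_1=\dots=y_l=n$ and $y_{l+1}=\dots=y_k=1$. The restriction of $\Phi$ is $\phi_{a',d'}$, where $a'=b+h_{l+1}+\dots+h_k$ and $d'=d+h_1+\dots+h_l$. The pair $(a',d')$ is uniformly distributed and the weight is $f(a')$. Hence the restriction maps $\rho$ to $\nu_f$, and it maps $y_1\cdots y_ku$ to $n^lu$.
\end{proof}

\begin{proposition}\label{sampling}
\begin{enumerate}
\item The measure $\nu$ has full support in $\Hom(\Z,X)$, and it is invariant under $\psi\mapsto g\psi$ for every $g\in L$.
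\item Let $f$ be a bounded measurable function on $\bG$, and let $u$ be a bounded Borel function on $X$ with $\E(f|\phi)=u\circ\phi$. Then for every $n\in\Z$ and every continuous function $\Psi$ on $\Hom(\Z,X)$ we have
$$\int_{\bG^2}f(a+nd)\Psi(\phi_{a,d})\,d\mu=\int u(\psi(n))\Psi(\psi)\,d\nu(\psi).$$
\end{enumerate}
\end{proposition}

\begin{proof} Let $\nu^l$ be the projection of $\nu$ to $\Hom(\Z,X_l)$. Let $\mathcal{P}_l$ be the compact group of polynomials $\Z\to A_l$ of degree at most $l$. Lemma \ref{invariance}, applied to $\pi_l\circ\phi$, shows that $\nu^l$ is $\mathcal{P}_l$-invariant. By (N1) the orbits of $\mathcal{P}_l$ are the non-empty fibers of the map $\Hom(\Z,X_l)\to\Hom(\Z,X_{l-1})$.

We prove the first statement for $\nu^l$ by induction on $l$. It is trivial for $l=0$. By compactness the support of $\nu^l$ projects onto the support of $\nu^{l-1}$. So it meets every orbit, and by invariance it is the whole space. Next, a $\mathcal{P}_l$-invariant measure is determined by its projection to $\Hom(\Z,X_{l-1})$. The measures $\nu^l$ and $g_*\nu^l$ are both invariant by (N3), and they have the same projection by induction. Hence they are equal.

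In the second statement we may assume that $n=0$, by changing $a$ to $a+nd$. Subtracting $u\circ\phi$ from $f$ we may also assume that $u=0$. We show by induction on $l$ that
$$\int f(a)\Psi(\pi_l\circ\phi_{a,d})\,d\mu=0$$
for every bounded $f$ with $\E(f|\phi)=0$ and every continuous $\Psi$ on $\Hom(\Z,X_l)$. For $l=0$ this says that $f$ has mean zero. For $l\geq1$, lemma \ref{invariance} allows us to replace $\Psi$ by its average over the polynomials in $\mathcal{P}_l$ that vanish at $0$. This average is a continuous function of the pair $(\psi(0),\pi_{l-1}\circ\psi)$. It is thus a uniform limit of finite sums of products $F(\psi(0))\Psi'(\pi_{l-1}\circ\psi)$. The function $f\cdot(F\circ\pi_l\circ\phi)$ again has zero conditional expectation with respect to $\phi$, and so the induction hypothesis applies to each product.
\end{proof}

\section{Induced removal}

\subsection{Shrinking an interval}

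A progression that imitates a word on the whole of $[N]$ has to fill almost the whole limit interval, and it must not leave this interval. We will make room for it using translations.

\begin{lemma}\label{flow} Let $X$ and $\theta$ be as in lemma \ref{position}.
\begin{enumerate}
\item There are a continuous homomorphism $\theta_*:L\to\T$ with $\theta(gy)=\theta(y)+\theta_*(g)$ and a one-parameter subgroup $(g_s)_{s\in\mathbb{R}}$ of $L$ with $\theta_*(g_s)=s$ modulo $1$.
\item If $\psi\in\Hom(\Z,X)$ and $s:\Z\to\mathbb{R}$ is affine then $n\mapsto g_{s(n)}\psi(n)$ is a morphism.
\item Let $1/4\leq\lambda\leq1/2$, $0<\sigma\leq1/16$ and $s(t)=\sigma(1-2t/\lambda)$. Then for every continuous $U\geq0$ we have
$$\int_{\theta(y)\in(0,\lambda)}U(g_{s(\theta(y))}y)\,d\mu_X(y)\leq2\int U\,d\mu_X.$$
\end{enumerate}
\end{lemma}

\begin{proof} The elements of $L$ commute with the transitive action of $A_1$ on $X_1$, so they act on $X_1$ by rotations. This gives $\theta_*$. It is surjective because $L$ is transitive and $\theta$ is not constant, and so the one-parameter subgroup exists.

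On a cube $v\mapsto n+v\cdot h$, applying $g_{s(n+v\cdot h)}$ amounts to applying one element of $L$ to all vertices and further elements to the faces $v_i=1$. The second statement follows from (N3).

The map $(t,y)\mapsto g_ty$ is a Borel bijection from $[0,1)\times\theta^{-1}(0)$ to $X$. Since $\mu_X$ is invariant under the flow, it corresponds to the product of the Lebesgue measure and a probability measure $\mu_0$. The integral on the left is therefore
$$\int_0^\lambda\int U(g_{t+s(t)}y)\,d\mu_0(y)\,dt.$$
The map $t\mapsto t+s(t)$ sends $(0,\lambda)$ into $(0,1)$ and has slope $1-2\sigma/\lambda\geq1/2$. A change of variables finishes the proof.
\end{proof}

\subsection{Persistent words}

\begin{definition} Let $(c_j)$ be a sequence of words. A word $w$ is {\bf persistent} if $\lim t(w,c_j)>0$.
\end{definition}

Both removal theorems are consequences of the next result.

\begin{theorem}[Approximation by persistent words]\label{persistent} Let $c_j$ be words of length $N_j$ with $\lim N_j=\infty$, and let $\epsilon>0$. Then for most $j$ the word $c_j$ is $\epsilon$-close to a persistent word.
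\end{theorem}

\begin{proof} We assume that $\epsilon<1$ and put $\eta=\epsilon/(17r)$. We choose primes $2N_j<P_j\leq4N_j$, regard $[N_j]$ as a subset of $\Z/P_j\Z$, and form the group $\bG$. Let $\lambda=\lim N_j/P_j$, so that $1/4\leq\lambda\leq1/2$. For a color $\alpha\in[r]$ let $f_\alpha$ be the limit of the indicator functions of the sets $c_j^{-1}(\alpha)$. Let
$$p_\alpha=\E(f_\alpha|\cZ),\qquad z_\alpha=1_{\{p_\alpha=0\}}.$$
Almost everywhere $\sum_\alpha f_\alpha$ is the indicator function of the $\cZ$-measurable set $\tau^{-1}((0,\lambda))$, and so the same holds for $\sum_\alpha p_\alpha$. Note also that $\int f_\alpha z_\alpha=\int p_\alpha z_\alpha=0$.

\medskip

\noindent{\bf The nilspace.}~~We apply lemma \ref{struct} to the functions $z_1,\dots,z_r$ and $e^{2\pi i\tau}$. It gives a balanced limit morphism $\phi=\lim\phi_j$ into a toral nilspace $X$ and continuous functions $q_\alpha:X\to[0,1]$ with $\|z_\alpha-q_\alpha\circ\phi\|_1\leq\eta$. Lemma \ref{position} gives the map $\theta$, and lemma \ref{flow} gives $\theta_*$ and $(g_s)$. We have
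\begin{equation}\label{qsmall}
\sum_\alpha\int f_\alpha\cdot(q_\alpha\circ\phi)\,d\mu\leq r\eta.
\end{equation}
Let $e=\sum_\alpha|z_\alpha-q_\alpha\circ\phi|$ and let $u:X\to[0,r]$ be a Borel function with $\E(e|\phi)=u\circ\phi$. Then $\int u\,d\mu_X\leq r\eta$.

We choose $0<\sigma\leq1/16$, and then a relatively compact open neighborhood $O$ of the identity in $L$, such that the following conditions hold.
\begin{enumerate}
\item We have $|q_\alpha(gy)-q_\alpha(y)|\leq\eta$ for all $\alpha$ and $y$, if $g\in O$ or if $g=g_s$ with $|s|\leq\sigma$.
\item For $g\in O$ the distance of $\theta_*(g)$ from $0$ is less than $\sigma/2$.
\end{enumerate}
Let $\kappa$ be a continuous probability density on $L$ supported in $O$, and put
$$U(y)=\int_Lu(gy)\kappa(g)\,dg.$$
Since $L$ is unimodular we have $U(hy)=\int u(gy)\kappa(gh^{-1})\,dg$, which is continuous in $h$. By transitivity $U$ is continuous on $X$. Moreover $\int U\,d\mu_X=\int u\,d\mu_X\leq r\eta$. None of these choices depends on $j$.

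\medskip

\noindent{\bf The morphism to be imitated.}~~By lemma \ref{flow} the formula
$$\psi_j(n)=g_{\sigma(1-2n/N_j)}\,\phi_j(n\bmod P_j)$$
defines an element of $\Hom(\Z,X)$. For most $j$ we have
$$\theta(\psi_j(n))=n/P_j+\tau_j+\sigma(1-2n/N_j).$$
Hence for most $j$ the values $\theta(\psi_j(n))$ with $n\in[N_j]$ lie in the interval $(3\sigma/4,\lambda-3\sigma/4)$ and increase strictly with $n$. By (\ref{qsmall}) we have
$$\lim\frac1{N_j}\sum_{n\in[N_j]}q_{c_j(n)}(\phi_j(n))=\frac1\lambda\sum_\alpha\int f_\alpha\cdot(q_\alpha\circ\phi)\,d\mu\leq4r\eta.$$
Since $\theta\circ\phi=\tau$ and $\phi$ maps $\mu$ to $\mu_X$, the last part of lemma \ref{flow} gives
$$\lim\frac1{N_j}\sum_{n\in[N_j]}U(\psi_j(n))=\frac1\lambda\int_{\theta(y)\in(0,\lambda)}U(g_{s(\theta(y))}y)\,d\mu_X(y)\leq8r\eta.$$
Thus for most $j$
\begin{equation}\label{average}
\frac1{N_j}\sum_{n\in[N_j]}\Bigl(q_{c_j(n)}(\phi_j(n))+U(\psi_j(n))\Bigr)<13r\eta.
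\end{equation}
From now on we fix one index $j$ with these properties and with $N_j\geq2$. We write $N=N_j$ and $c=c_j$, and show that $c$ is $\epsilon$-close to a persistent word.

\medskip

\noindent{\bf Conditioning.}~~There is an open neighborhood $\mathcal{V}$ of $\psi_j$ in $\Hom(\Z,X)$ such that every $\psi\in\mathcal{V}$ satisfies
$$|q_\alpha(\psi(n))-q_\alpha(\psi_j(n))|\leq\eta,\quad|U(\psi(n))-U(\psi_j(n))|\leq\eta,\quad\theta(\psi(n))\in(\sigma/2,\lambda-\sigma/2)$$
for all $n\in[N]$ and $\alpha\in[r]$, and also $\theta(\psi(1))<\theta(\psi(2))$. Since $\nu$ has full support, there is a continuous function $\Psi_0\geq0$ supported in $\mathcal{V}$ with $\int\Psi_0\,d\nu=1$. Let
$$\Psi(\psi)=\int_L\Psi_0(g^{-1}\psi)\kappa(g)\,dg.$$
By the $L$-invariance of $\nu$, the measure $\Psi\,d\nu$ is the distribution of $g\psi$, where $g$ and $\psi$ are independent with distributions $\kappa\,dg$ and $\Psi_0\,d\nu$. In particular $d\mu'=\Psi(\phi_{a,d})\,d\mu$ is a probability measure on the pairs $(a,d)\in\bG^2$. Put $x_n=a+nd$. By the choice of $\mathcal{V}$ and $O$ we have $\mu'$-almost surely
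\begin{equation}\label{inside}
\tau(x_n)\in(0,\lambda)\text{ for all }n\in[N],\qquad\tau(x_1)<\tau(x_2).
\end{equation}

We have $z_\alpha\leq q_\alpha\circ\phi+e$. For $n\in[N]$, the second part of proposition \ref{sampling} applied to $e$ gives
\begin{align*}
\int z_{c(n)}(x_n)\,d\mu'&\leq\int q_{c(n)}(\psi(n))\Psi(\psi)\,d\nu+\int u(\psi(n))\Psi(\psi)\,d\nu\\
&=\int q_{c(n)}(\psi(n))\Psi(\psi)\,d\nu+\int U(\psi(n))\Psi_0(\psi)\,d\nu\\
&\leq q_{c(n)}(\phi_j(n))+3\eta+U(\psi_j(n))+\eta.
\end{align*}
The three errors $\eta$ in the first term come from $g\in O$, from the neighborhood $\mathcal{V}$, and from the difference between $\psi_j$ and $\phi_j$. Call $n$ {\bf bad} for $(a,d)$ if $p_{c(n)}(x_n)=0$. By (\ref{average}) the $\mu'$-expected number of bad indices is less than $17r\eta N=\epsilon N$. It follows that on a set of pairs $(a,d)$ of positive $\mu$-measure (\ref{inside}) holds and at most $\epsilon N$ indices are bad.

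\medskip

\noindent{\bf Recoloring.}~~Each $x_n$ is uniformly distributed under $\mu$. So for almost every pair in this set we have $\sum_\alpha p_\alpha(x_n)=1$ for all $n\in[N]$. We put $w(n)=c(n)$ if $n$ is not bad, and otherwise we let $w(n)$ be the first color $\alpha$ with $p_\alpha(x_n)>0$. The word $w$ is $\epsilon$-close to $c$. There are finitely many possibilities for $w$. Hence there are a single word $w$ and a rational number $t_0\in(0,\lambda)$ such that
$$\int1_{(0,t_0)}(\tau(x_1))\,1_{(t_0,\lambda)}(\tau(x_2))\prod_{n=1}^Np_{w(n)}(x_n)\,d\mu>0.$$
The function $f_\alpha-p_\alpha$, and its product with any bounded Borel function of $\tau$, has zero conditional expectation with respect to $\cZ$. By lemma \ref{struct} and (\ref{neumann}) the integral does not change if we replace the functions $p_{w(n)}$ by $f_{w(n)}$ one at a time.

Consequently there is $\gamma>0$ such that, for most indices $i$, at least $\gamma P_i^2$ progressions $x_1,\dots,x_N$ in $\Z/P_i\Z$ lie in $[N_i]$, satisfy $x_1<x_2$, and have $c_i(x_n)=w(n)$ for all $n$. Since $P_i>2N_i$, these are increasing progressions of integers. They give distinct occurrences of $w$ in $c_i$, and so $w$ is persistent.
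\end{proof}

\subsection{Removal and testing}

\noindent{\it Proof of theorem \ref{words}:}~~Assume that the statement fails for $\cF$ and $\epsilon$. For every $j$ let $c_j$ be a counterexample with $K=j$, of length $N_j$. Since $c_j$ is not $\cF$-free, some $w\in\cF$ of length at most $N_j$ has $t(w,c_j)\geq1/N_j^2$. This forces $N_j^2>j$, so the lengths tend to infinity. No member of $\cF$ is persistent.

We observe that if $w'$ occurs in a persistent word $w$ then $w'$ is persistent. Indeed, let $(a_0,d_0)$ be an occurrence of $w'$ in $w$, with $d_0=1$ if $w'$ has length one. Then $(a,d)\mapsto(a+(a_0-1)d,d_0d)$ maps the occurrences of $w$ in $c_j$ injectively to occurrences of $w'$. It follows that every persistent word is $\cF$-free. This contradicts theorem \ref{persistent}.\qed

\medskip

A set $\mathcal{P}$ of words is called {\bf hereditary} if every word that occurs in a member of $\mathcal{P}$ is in $\mathcal{P}$.

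\begin{corollary} For every hereditary property $\mathcal{P}$ and every $\epsilon>0$ there is a randomized test which reads a bounded number of letters of a word $c$, accepts if $c\in\mathcal{P}$, and rejects with probability at least $2/3$ if $c$ is not $\epsilon$-close to a member of $\mathcal{P}$.
\end{corollary}

\begin{proof} Let $\cF$ be the complement of $\mathcal{P}$. A word is $\cF$-free if and only if it is in $\mathcal{P}$. Let $K$ be given by theorem \ref{words}. We choose $(a,d)\in[N]^2$ uniformly, read the letters at those of $a,a+d,\dots,a+(K-1)d$ that lie in $[N]$, and reject if an initial segment of the result is in $\cF$. Members of $\mathcal{P}$ are never rejected. A word that is not $\epsilon$-close to $\mathcal{P}$ is rejected with probability at least $1/K$. We repeat this $2K$ times.
\end{proof}

\subsection{Linear patterns}

We use the ordinary removal lemma of Kr\'al', Serra and Vena \cite{KSV} and Shapira \cite{Sh} in the following form, which is obtained by embedding $[N]$ in a field of prime order $O_M(N)$. {\it For every integer matrix $M$ with $m$ columns and every $\gamma>0$ there is $\delta>0$ such that the following holds for large $N$. If $S_1,\dots,S_m\subseteq[N]$ and $Mx=0$ has at most $\delta N^{m-\rk M}$ solutions in $S_1\times\dots\times S_m$, then all these solutions can be destroyed by deleting at most $\gamma N$ elements from each $S_i$.}

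\begin{lemma}\label{nopattern} Let $c_j$ be words of length $N_j$ with $\lim N_j=\infty$. If $H=(M,w)$ is a pattern with $\lim t(H,c_j)=0$ then no persistent word has an instance of $H$.
\end{lemma}

\begin{proof} Let $(n_1,\dots,n_m)$ be an instance of $H$ in a word $c'$. The row sums of $M$ are zero. So every occurrence $(a,d)$ of $c'$ in $c_j$ gives the instance $x_i=a+(n_i-1)d$ of $H$ in $c_j$. Let $\gamma>0$. For most $j$ we can delete at most $\gamma N_j$ elements from each set $S_i=c_j^{-1}(w_i)$ so that no instance remains. For fixed $i$, a given value of $x_i$ arises from at most $N_j$ pairs $(a,d)$. Hence $t(c',c_j)\leq m\gamma$ for most $j$. Since $\gamma$ is arbitrary, $c'$ is not persistent.
\end{proof}

\noindent{\it Proof of theorem \ref{patterns}:}~~The set $\cH$ is countable, so it is the union of an increasing sequence of finite sets $\cH_j$. If the statement fails then for every $j$ there is a counterexample $c_j$ with $\cH_0=\cH_j$ and $\delta=1/j$. Thus $\lim t(H,c_j)=0$ for every $H\in\cH$. A fixed word that contains an instance of a member of $\cH$ can be equal to $c_j$ for only finitely many $j$, so the lengths tend to infinity. By theorem \ref{persistent} some $c_j$ is $\epsilon$-close to a persistent word. By lemma \ref{nopattern} this word has no instance of any member of $\cH$, which is a contradiction.\qed

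\subsection{Cyclic groups}

The counterexample is the period doubling sequence, that is, the parity of the $2$-adic valuation. For $n\geq3$ let $c_0:\Z/2^n\Z\to\{0,1\}$ assign to each $x\neq0$ the parity of its valuation, and let $c_0(0)=0$. Both colors have density at least $1/4$.

\begin{lemma}\label{doubling} If $a,a+d,\dots,a+7d$ is alternating for $c_0$ then $d$ is a multiple of $2^{n-2}$. On the other hand every non-constant coloring $\Z/2^n\Z\to\{0,1\}$ has an alternating progression, possibly with repeated terms.
\end{lemma}

\begin{proof} Assume that $d$ has valuation $k\leq n-3$. If $a$ is not divisible by $2^k$ then all terms have the same valuation. Otherwise the terms are $2^k(a'+id')$ with $d'$ odd, and $a'+id'$ runs through all residues modulo $8$. The residues $2$ and $4$ belong to indices $i$ of the same parity, and the corresponding terms have valuations $k+1$ and $k+2$. So the progression is not alternating.

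Let $f$ be a non-constant coloring and let $2^m$ be its smallest period, where $m\geq1$. There is an $x$ with $f(x)=0$ and $f(x+2^{m-1})=1$. The progression with first term $x$ and difference $2^{m-1}$ is alternating.
\end{proof}

\noindent{\it Proof of theorem \ref{cyclic}:}~~Choose $n\geq3$ with $4/2^n\leq\delta$, and an odd prime $q$ which is large in terms of $n$. The group $G=\Z/2^n\Z\times\Z/q\Z$ is cyclic. Let $c(x,y)=c_0(x)$. By lemma \ref{doubling} at most $\delta|G|^2$ pairs give an alternating progression.

Assume that $c'$ differs from $c$ in fewer than $|G|/8$ places. For more than half of the values $y$, the coloring $c'(\cdot,y)$ differs from $c_0$ in fewer than $2^n/4$ places, and so it is not constant. Hence there is a non-constant coloring $f$ such that $c'(\cdot,y)=f$ for a set of values $y$ of density at least $2^{-2^n-1}$. By Szemer\'edi's theorem \cite{Szem} this set contains a progression $y_0,\dots,y_7$ with distinct terms. By lemma \ref{doubling} there is an alternating progression $x_0,\dots,x_7$ for $f$. The points $(x_i,y_i)$ are distinct and form an alternating progression for $c'$.\qed

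\begin{remark} On the positive integers the period doubling sequence has no alternating progression at all. The obstruction in theorem \ref{cyclic} is that no non-constant coloring whose period is a power of two shares this property. In the proof of theorem \ref{persistent} the new word is read from a progression in $\bG$, and nothing makes it periodic. This is why the argument works on intervals and does not decide the case of cyclic groups of prime order.
\end{remark}

\end{document}
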